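\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\LL}{{\mathcal L}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\title{Rapid polynomial approximation on nowhere flat sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

{\small\noindent\textbf{Abstract.}
The Bernstein-Walsh-Siciak theorem applies to compact sets with a continuous extremal function. In this paper we derive this regularity from geometry. We prove that a compact set in $\C^N$ has uniformly positive capacity at every point and scale if and only if it is nowhere close to a complex hyperplane. This extends Pommerenke's theorem on uniformly perfect sets to several variables, and shows that the local Markov inequality of Jonsson and Wallin implies the global one in every dimension. We also describe the local Markov inequalities of Bos and Milman by extremal functions, and prove that an attractor of locally invertible holomorphic contractions either lies in a proper analytic set or has a H\"older continuous extremal function. The Bernstein-Walsh-Siciak theorem follows for all these regular sets, in $\C^N$ and on a class of Stein manifolds.\par}

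\section{Introduction}

The Bernstein-Walsh-Siciak theorem \cite{Sic62} may be stated as follows:
\begin{center}
Let $K\subset\C^N$ be compact with $V_K$ continuous, and let $L>1$. A function $f$ on $K$\\
satisfies $\limsup_{n\to\infty}d_K(f,\mathcal P_n)^{1/n}\leq L^{-1}$ if and only if\\
it extends holomorphically to $\{V_K<\log L\}$.
\end{center}
In this statement $d_K(f,\mathcal P_n)$ is the uniform distance on $K$ from $f$ to the polynomials of degree at most $n$, and $V_K$ is the Siciak-Zakharyuta extremal function. Zeriahi \cite{Zer91,Zer96} carries the theorem over to affine algebraic varieties, and Sn\ae bjarnarson \cite{Sn} to Stein manifolds satisfying a curvature condition. In every version the equivalence rests on the regularity of $K$. This hypothesis is hard to verify, because $V_K$ involves the polynomials of all degrees at once.

In one variable there is a simple geometric test. Pommerenke \cite{Pom} proves that the logarithmic capacity of $K\cap B(a,r)$ is comparable to $r$, for all $a\in K$ and $r\leq 1$, if and only if $K$ is uniformly perfect. Bia\l as and Volberg \cite{BV} show that the Cantor set has a H\"older continuous Green function and satisfies the \emph{global Markov inequality} $\|\nabla p\|_K\leq C(\deg p)^m\|p\|_K$. Lithner \cite{Lit} obtains the same for all uniformly perfect sets.

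In several variables size is a poor guide. A complex hypersurface is pluripolar, while a product of Cantor sets of arbitrarily small dimension need not be. The standard regular sets are products, filled Julia sets, sets whose points can be reached by polynomial cusps \cite{PP}, and generic submanifolds \cite{SZ}. The general criteria of Siciak \cite{Sic97} and Nguyen \cite{Ng} assume lower bounds for capacities. Very recently Bia\l as-Cie\.z and Pierzcha\l a \cite{BP} proved that the global Markov inequality is equivalent to the H\"older continuity of $V_K$. That is again a condition on all degrees at once.

The theory of function spaces has its own class of good sets. Jonsson and Wallin \cite{JW} study the sets $K\subset\R^N$ satisfying the \emph{local Markov inequality}
\begin{align}\label{JW}
|\nabla p(a)|\leq \frac{c_n}{r}\|p\|_{K\cap B(a,r)},\qquad p\in\mathcal P_n,\ a\in K,\ 0<r\leq1,
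\end{align}
with no control on the constants $c_n$. It is enough to have (\ref{JW}) for $n=1$, where it says that $K$ is nowhere close to a hyperplane. The same sets are called hyperplane diffuse in Diophantine approximation \cite{BFKRW}, and they are the sets with a Whitney extension operator that loses no derivatives \cite{FJW16}. As far as we know, for $N\geq2$ it has not been decided whether they satisfy the global Markov inequality, or even whether they can be pluripolar.

In this paper we prove Pommerenke's theorem in $\C^N$, with this geometric condition in place of uniform perfectness. It follows that $V_K$ is H\"older continuous and that $c_n$ in (\ref{JW}) grows at most like a power of $n$. We then treat two classes of sets which may become flat at small scales: sets with a local Markov inequality of any exponent, and attractors of holomorphic contractions which need not be conformal. Section 3 contains the statements, Section 4 applies them to self-similar sets, self-affine sets and Brownian paths, and Section 5 contains the proofs.

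The method is to follow a plurisubharmonic (psh) function through smaller and smaller scales, moving within $K$ so that its rate of growth decays geometrically. The main step, Theorem \ref{key}, is a complex counterpart of Logunov's simplex lemma for solutions of elliptic equations \cite{Log}, with $N+1$ vertices in place of $2N+1$. It is also related to the cone splitting of Cheeger and Naber \cite{CN} and to the Schwarz lemmas of transcendence theory \cite{Wal}. The choice of nested balls avoiding hyperplanes is familiar from \cite{BFKRW}, and our use of $L^2$ estimates follows Bombieri \cite{Bom} and Demailly \cite{Dem}.

\section{Preliminaries}

Throughout, $B(a,r)$ is a closed Euclidean ball, hyperplanes are complex and affine unless we say otherwise, and psh functions are not identically $-\infty$ on any open set. The Lelong class $\LL$ consists of the psh functions on $\C^N$ with $u\leq\log^+|z|+O(1)$. For a compact set $K$ we have
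\[
V_K=\sup\{u\in\LL;\ u|_K\leq0\}=\sup\{\tfrac1n\log|p|;\ p\in\mathcal P_n,\ \|p\|_K\leq1,\ n\geq1\},
\]
and $K$ is non-pluripolar if and only if $V_K$ is bounded on some ball \cite[Chapter 5]{Kli}. We call $K$ \emph{locally regular} if $V_{K\cap B(a,r)}(z)\to0$ as $z\to a$, for all $a\in K$ and $r>0$. A bound $V_K\leq C\dist(\cdot,K)^\alpha$ near $K$ makes $V_K$ H\"older continuous on $\C^N$ \cite[Proposition 3.5]{Sic97}.

\begin{definition}
If $u$ is psh in a neighborhood of $B(a,r)$, we write
\[
M_u(a,r)=\max_{B(a,r)}u,\qquad \nu_u(a,r)=\frac{\partial^+M_u(a,r)}{\partial\log r},
\]
where the derivative is taken from the right. The index $u$ is often omitted.
\end{definition}

The function $M(a,r)$ is non-decreasing and convex in $\log r$. Hence
\begin{align}\label{convex}
\nu(a,\rho)\log\frac r\rho\leq M(a,r)-M(a,\rho)\leq\nu(a,r)\log\frac r\rho,\qquad 0<\rho\leq r.
\end{align}
As $r\to0$, $M(a,r)$ decreases to $u(a)$ and $\nu(a,r)$ decreases to the Lelong number $\nu(a,0)$. If $\nu(a,r)=0$ then $u$ is constant on $B(a,r)$, by the maximum principle. If $u\in\LL$ then $\nu\leq1$.

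We use the following three results. In the last one $\omega$ is the Fubini-Study form of volume one, so the $\omega$-psh functions are the functions $u-\frac12\log(1+|z|^2)$ with $u\in\LL$.

\begin{proposition}\label{known}\leavevmode
\begin{enumerate}[(i)]
\item \textup{(Ohsawa-Takegoshi \cite{OT}, see \cite{Dem}.)} If $u$ is psh on an open ball of radius $R$ and $u(z)>-\infty$, then there is a holomorphic function $f$ on the ball with $f(z)=e^{u(z)}$ and $\int|f|^2e^{-2u}\leq C_NR^{2N}$.
\item \textup{(Siu \cite{Siu}.)} If $u$ is psh on a domain $\Omega$ and $\eta>0$, then $\{x;\ \nu_u(x,0)\geq\eta\}$ is a proper closed analytic subset of $\Omega$.
\item \textup{(Dinh-Nguy\^en \cite{DN}.)} Let $\mu$ be a probability measure on $\PP^N$. If $v\mapsto\int v\,d\mu$ is finite and H\"older continuous for the $L^1$ distance on the $\omega$-psh functions with $\int v\,\omega^N=0$, then $\mu=(\omega+dd^c\varphi)^N$ for a H\"older continuous $\omega$-psh function $\varphi$.
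\end{enumerate}
\end{proposition}

Now let $X$ be a connected Stein manifold with a psh exhaustion $\psi$. As in \cite{Zer91,Sn}, $\mathcal P^\psi_t$ is the space of $f\in\mathcal O(X)$ with $\log|f|\leq t\psi^++O(1)$, the class $\LL_\psi$ consists of the psh functions $u\leq\psi^++O(1)$, and $V_{K,\psi}=\sup\{u\in\LL_\psi;\ u|_K\leq0\}$. We call $\psi$ \emph{admissible} if the following two conditions hold.
\begin{enumerate}[(a)]
\item The form $i\partial\bar\partial e^\psi$ is smooth and strictly positive off a compact set $S$, and $\psi$ is Ricci compensable and induces an integral estimate for holomorphic functions in the sense of \cite[Definition 3.1]{Sn}.
\item The difference $\psi^+-\tau^+$ is bounded for some psh exhaustion $\tau$ which is maximal off a compact set.
\end{enumerate}
Examples are $\log(1+|z|^2)$ on $\C^N$ or on an affine algebraic manifold, and $|\operatorname{Im}z|$ on $\C^N/\Z^N$. The curvature and integral conditions in (a) enter only through the next statement.

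\begin{proposition}[\cite{Zer91}; \cite{Sn}, Theorem 3.2 and Proposition 3.3]\label{source}
Let $\psi$ be admissible and $K\subset X$ be compact and non-pluripolar. Then the upper semicontinuous regularization $V^*_{K,\psi}$ belongs to $\LL_\psi$. If $V_{K,\psi}$ is continuous and $L>1$, then a function $f$ on $K$ extends holomorphically to $\{V_{K,\psi}<\log L\}$ if and only if $\limsup_{t\to\infty}d_K(f,\mathcal P_t^\psi)^{1/t}\leq L^{-1}$.
\end{proposition}

\section{Results}

We now state our theorems, leaving the proofs to Section 5. The geometric notion behind them is the following.

\begin{definition}
Let $0<\epsilon\leq1/2$. A set $E\subset\C^N$ is $\epsilon$-flat in $B(a,r)$ if there is a hyperplane $H$ with $\dist(x,H)\leq\epsilon r$ for all $x\in E\cap B(a,r)$. A non-empty compact set $K$ is $\epsilon$-non-flat if it is not $\epsilon$-flat in any ball $B(a,r)$ with $a\in K$ and $0<r\leq1$. It is uniformly non-flat if this holds for some $\epsilon$.
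\end{definition}

For $N=1$ hyperplanes are points, and the uniformly non-flat sets are the uniformly perfect ones. Our main theorem extends the results of Pommerenke and Lithner to all $N$.

\begin{theorem}\label{main}
For a non-empty compact set $K\subset\C^N$ the following are equivalent. In (ii)--(iv) we require one constant $\Gamma>0$ for all $a\in K$ and $0<r\leq1$.
\begin{enumerate}[(i)]
\item $K$ is uniformly non-flat.
\item $V_{K\cap B(a,r)}\leq\Gamma$ on $B(a,r)$.
\item $V_{K\cap B(a,r)}(z)\leq\Gamma\,(|z-a|/r)^{1/\Gamma}$ for all $z\in\C^N$.
\item $|\nabla p(a)|\leq (en)^\Gamma r^{-1}\|p\|_{K\cap B(a,r)}$ for all $n\geq1$ and $p\in\mathcal P_n$.
\end{enumerate}
If $K$ is $\epsilon$-non-flat we can take $\Gamma=C_N\log(1/\epsilon)$, where $C_N$ depends only on $N$. Conversely, each of (ii)--(iv) makes $K$ $\epsilon$-non-flat whenever $\epsilon<e^{-\Gamma}$.
\end{theorem}

Condition (ii) says that the Siciak capacity of $K\cap B(a,r)$ relative to $B(a,r)$ is at least $e^{-\Gamma}$. Taking $r=1$ in (iii) and (iv) we see that (\ref{JW}), for $n=1$ alone, implies both the H\"older continuity of $V_K$ and the global Markov inequality.

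Theorem \ref{main} describes regularity which is invariant under scaling. It does not cover all regular sets, since a cusp is flat near its tip. To allow for such sets, Bos and Milman \cite{BM} introduce an exponent $s\geq1$. We say that $K$ satisfies $\mathrm{LMI}(s)$ if for every $n$ there is a constant $c_n$ such that
\[
|\partial^\alpha p(a)|\leq c_nr^{-s|\alpha|}\|p\|_{K\cap B(a,r)},\qquad p\in\mathcal P_n,\ |\alpha|\leq n,\ a\in K,\ 0<r\leq1 .
\]
Again nothing is assumed about the growth of $c_n$.

\begin{theorem}\label{lmi}
Let $K\subset\C^N$ be compact and $s\geq1$. Then $K$ satisfies $\mathrm{LMI}(s')$ for every $s'>s$ if and only if
\begin{align}\label{littleo}
\sup_{a\in K}\ \sup_{B(a,r^s)}V_{K\cap B(a,r)}=o\big(\log(1/r)\big),\qquad r\to0.
\end{align}
Every such set is locally regular.
\end{theorem}

For $K\subset\R^N$, Frerick, Jord\'a and Wengenroth \cite{FJW11} prove that the first condition holds exactly when the smooth Whitney jets on $K$ have a linear extension operator for which the $C^m$ norm of the extension is controlled by the Whitney norm of order $(s+\eta)m$, for all $m$ and $\eta>0$. So the best loss of derivatives can be read from extremal functions. For related regularity results in the plane see \cite{BE}.

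Next let $\Omega\subset\C^N$ be a bounded domain, and let $f_1,\dots,f_m:\Omega\to\Omega$ be holomorphic maps with nowhere vanishing Jacobians and with images relatively compact in $\Omega$. Their \emph{attractor} is the unique non-empty compact set $K\subset\Omega$ with $K=\bigcup f_i(K)$. The maps need not be conformal, and the pieces $f_i(K)$ may overlap.

\begin{theorem}\label{ifs}
The attractor $K$ is pluripolar if and only if it lies in a proper analytic subset of $\Omega$. Otherwise there are $C,\alpha,\beta>0$ such that
\begin{align}\label{lochcp}
V_{K\cap B(a,r)}(z)\leq Cr^{-\beta}|z-a|^\alpha,\qquad a\in K,\ |z-a|\leq r\leq1 .
\end{align}
In that case $K$ is locally regular and $V_K$ is H\"older continuous.
\end{theorem}

In one variable, results of this kind follow from the uniform perfectness of attractors \cite{Sta}. The three theorems supply the hypothesis on $K$ in the Bernstein-Walsh-Siciak theorem.

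\begin{theorem}\label{bws}
Let $\psi$ be an admissible exhaustion of the Stein manifold $X$, and let $K\subset X$ be compact and non-empty. Assume that each point of $K$ lies in a compact subset of $K$ which, in some holomorphic chart, is uniformly non-flat, or satisfies some $\mathrm{LMI}(s)$, or is an attractor lying in no proper analytic subset of its domain $\Omega$. Then $V_{K,\psi}$ is continuous. For $L>1$, a function $f$ on $K$ satisfies
\[
\limsup_{t\to\infty}d_K(f,\mathcal P^\psi_t)^{1/t}\leq L^{-1}
\]
if and only if it extends holomorphically to the neighborhood $\{V_{K,\psi}<\log L\}$ of $K$.
\end{theorem}

The natural measures on these sets are also regular. We call a probability measure $\mu$ with compact support $K$ \emph{uniformly non-flat} if for some $\epsilon\in\,]0,1/2]$ we have
\begin{align}\label{nfm}
\mu\{x\in B(a,r);\ \dist(x,H)>\epsilon r\}\geq\epsilon\,\mu(B(a,3r))
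\end{align}
for all $a\in K$, $0<r\leq1$ and all hyperplanes $H$. This includes the absolutely decaying doubling measures of \cite{KLW}. An \emph{invariant measure} on an attractor is a probability measure with $\mu=\sum p_i(f_i)_*\mu$, where $p_i>0$ and $\sum p_i=1$.

\begin{theorem}\label{measures}
Let $\mu$ be a uniformly non-flat measure, or an invariant measure on an attractor lying in no proper analytic subset of $\Omega$. Then there are $C,\alpha>0$ such that
\begin{align}\label{meas}
\int\big(M_u(x,\delta)-u(x)\big)\,d\mu(x)\leq C\delta^\alpha,\qquad u\in\LL,\ 0<\delta\leq1.
\end{align}
Moreover $\mu=(\omega+dd^c\varphi)^N$ for a H\"older continuous $\omega$-psh function $\varphi$ on $\PP^N$.
\end{theorem}

For the volume on a generic real submanifold the last conclusion is due to Vu \cite{Vu}. Theorem \ref{main} and the first case of Theorem \ref{measures} come from the following property of an arbitrary psh function.

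\begin{theorem}\label{key}
Let $\frac N{N+1}<\theta<1$. There is a constant $k=k(N,\theta)\geq4$ with the following property. If $0<\epsilon\leq1/2$, $A=\epsilon^{-k}$ and $u$ is psh in a neighborhood of $B(a,Ar)$, then
\[
E=\{x\in B(a,r);\ \nu_u(x,r/A)>\theta\,\nu_u(a,Ar)\}
\]
is $\epsilon$-flat in $B(a,r)$.
\end{theorem}

The number $\frac N{N+1}$ cannot be lowered, because the product of the barycentric coordinates of a simplex has degree $N+1$ and vanishes to order $N$ at each vertex. One consequence is that every pluripolar set, with no assumption of uniformity, is governed by flat sets at most scales.

\begin{corollary}\label{structure}
Let $P\subset\C^N$ be pluripolar and $0<\epsilon\leq1/2$. There are $\rho\in\,]0,1[$ and sets $E_j\subset\C^N$, with $E_j$ $\epsilon$-flat in every ball of radius $\rho^j$, such that
\[
\liminf_{n\to\infty}\frac{\#\{1\leq j\leq n;\ x\notin E_j\}}{\log n}\leq C_N,\qquad x\in P,
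\]
where $C_N$ depends only on $N$.
\end{corollary}

\section{Examples}

Two elementary propositions make the hypotheses easy to check. The examples follow them.

\begin{proposition}\label{real}
Let $K$ be a compact subset of $\R^d$, where $\R^d$ is either $\R^N\subset\C^N$ or $\R^{2N}=\C^N$. If $K$ is uniformly non-flat with respect to the real hyperplanes of $\R^d$, then it is uniformly non-flat.
\end{proposition}
\begin{proof}
The distance to a complex hyperplane is $|l|$, where $l$ is affine and $|\nabla l|=1$. On $\R^d$ one of the real affine functions $\operatorname{Re}l$, $\operatorname{Im}l$ has a gradient of length at least $1/\sqrt2$.
\end{proof}

\begin{proposition}\label{affine}
Let $K$ be the attractor of invertible affine contractions of $\C^N$, with $\Omega$ a large ball. If $K$ lies in a proper analytic subset of $\Omega$, then it lies in an algebraic hypersurface.
\end{proposition}
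\begin{proof}
Place the origin at the fixed point of $T=f_1$. Then $T^jK\subset K$ for all $j$, and some holomorphic germ $g\neq0$ at the origin vanishes on $K$. Choose linear coordinates in which $T$ is in Jordan form, with diagonal $\lambda=(\lambda_1,\dots,\lambda_N)$. Let $W_\rho$ be the span of the monomials $z^\alpha$ with $|\lambda^\alpha|=\rho$. It has finite dimension, and composition with $T$ acts on it with eigenvalues of modulus $\rho$.

Let $\rho$ be the largest number for which the Taylor series of $g$ has a component $g_\rho\neq0$ in $W_\rho$. Then $\|g_\rho\circ T^j\|^{1/j}\to\rho$ for any norm on $W_\rho$. The function $g-g_\rho$ is a finite sum of elements of spaces $W_{\rho'}$ with $\rho'<\rho$, plus a remainder vanishing to as high an order as we wish. Hence $\limsup_j\|(g-g_\rho)\circ T^j\|_K^{1/j}<\rho$. Since $g\circ T^j=0$ on $K$ for large $j$, every limit point of $g_\rho\circ T^j/\|g_\rho\circ T^j\|$ is a non-zero polynomial vanishing on $K$.
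\end{proof}

\textbf{Self-similar sets.} Let $K\subset\R^N$ be the attractor of finitely many contracting similarities, and assume that it lies in no real hyperplane. Then $K$ has positive width. Each ball $B(a,r)$ with $a\in K$ and $r\leq1$ contains a subset of $K$ similar to $K$ with ratio at least $cr$. So $K$ is uniformly non-flat and Theorem \ref{main} applies. This covers the von Koch curve and the Sierpi\'nski gasket in $\R^2\subset\C^2$. It also covers the Cantor sets generated by $N+1$ homotheties centered at the vertices of a simplex, whose dimension can be arbitrarily small. A $C^1$ diffeomorphism of $\R^N$ is affine up to an error $o(r)$ on balls of radius $r$, so the image of $K$ under any such map is also uniformly non-flat.

\medskip
\textbf{Self-affine sets.} By Theorem \ref{ifs} and Proposition \ref{affine}, a self-affine set is pluripolar if and only if some non-zero polynomial vanishes on it. Hyperplanes are not enough here, since an arc of a parabola is self-affine. The graph of Takagi's nowhere differentiable function is the attractor of
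\[
(x,y)\mapsto\tfrac12(x,\,x+y),\qquad (x,y)\mapsto\tfrac12(1+x,\,1-x+y).
\]
It lies in no algebraic curve, so it satisfies (\ref{lochcp}) in $\C^2$.

\medskip
\textbf{Brownian paths.} Let $W$ be Brownian motion in $\R^d$, with $\R^d$ as in Proposition \ref{real}. Then $W([0,1])$ is almost surely non-pluripolar in $\C^N$. By Theorem \ref{main} it suffices to find a uniformly non-flat compact subset of the path.

For $I=[t,t+h]$ put
\[
W_I=W(t),\qquad \xi_I=\frac{W(t+h)-W(t)}{\sqrt h},\qquad b_I(s)=\frac{W(t+sh)-W(t)}{\sqrt h}-s\xi_I .
\]
Let $q=d+3$ and $s_i=i/(q+1)$ for $1\leq i\leq q$, and let $m$ be a multiple of $q+1$. Form a tree of intervals with root $[0,1]$, in which the children of $I$ are the $q$ intervals of length $h/m^2$ starting at the points $t+s_ih$. The restrictions of the Brownian bridges $b_I$ to $m^{-2}\Z\cap[0,1]$ are independent as $I$ runs through the tree. Call $I$ good if
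\[
|b_I(s_i)|\leq R,\qquad m|b_I(s_i+m^{-2})-b_I(s_i)|\leq R,\qquad 1\leq i\leq q,
\]
and no $d+2$ of the points $(s_i,b_I(s_i))$ lie within distance $1/R$ of a real hyperplane of $\R^{1+d}$.

Any $d+2$ of these points are almost surely affinely independent. So, given $\delta\leq1/(4q^2)$, we can choose $R\geq1$ independently of $m$ so that $I$ is good with probability at least $1-\delta$, and $|\xi_{[0,1]}|\leq R$ with probability at least $1-\delta$. Now fix $m\geq12R^2$. Let $y_n$ be the probability that no subtree of depth $n$ from the root consists of good intervals and has $q-1$ children at each inner vertex. Then $y_0\leq\delta$ and $y_{n+1}\leq\delta+q^2y_n^2$, so $y_n\leq2\delta$ for all $n$. With probability at least $1-3\delta$ we thus have an infinite subtree of this kind, and by induction $|\xi_I|\leq2R$ on it.

Let $K$ be the compact set of limits of $W_I$ along the branches of this subtree. If $I$ has generation $j$, its children $J$ satisfy $W_J=W_I+m^{-j}(b_I(s_i)+s_i\xi_I)$. So the points of $K$ descending from $I$ are within $6Rm^{-j}$ of $W_I$. Given a real hyperplane of $\R^d$, one of the $d+2$ chosen points $W_J$ is at distance more than $m^{-j}/R$ from it. The descendants of that $J$ are at distance more than $m^{-j}/(2R)$. Hence $K$ is uniformly non-flat, and we let $\delta\to0$.

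\section{Proofs}

We first record how $M$ and $\nu$ change when the center is moved.

\begin{lemma}\label{move}
Let $u$ be psh in a neighborhood of the balls involved.
\begin{enumerate}[(i)]
\item If $b\in B(a,r)$ and $0<\rho\leq r$, then $M(b,\rho)\geq M(a,r)-2\nu(a,7r)\log(2r/\rho)$.
\item If $|x-y|\leq R/2$ and $T>1$, then $\nu(x,R)\leq\big(1+\frac{\log4}{\log T}\big)\nu(y,2TR)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) We have $B(a,r)\subset B(b,2r)$ and $B(b,2er)\subset B(a,7r)$. By (\ref{convex}),
\[
\nu(b,2r)\leq M(a,7r)-M(a,r)\leq2\nu(a,7r).
\]
Now use $M(b,\rho)\geq M(b,2r)-\nu(b,2r)\log(2r/\rho)$.

(ii) By (\ref{convex}),
\begin{align*}
\nu(x,R)\log T&\leq M(x,TR)-M(x,R)\\
&\leq M(y,2TR)-M(y,R/2)\leq\nu(y,2TR)\log(4T).\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of Theorem \ref{key}]
In this proof $C,c,c_0$ are positive constants depending only on $N$. Note that $A\geq16$. If $\nu(a,Ar)=0$ then $E$ is empty. Otherwise we may assume that $a=0$, $r=1$, $M(0,1)=0$ and $\nu(0,A)=1$. By (\ref{convex}) we have $u\leq\log^+|z|$ on $B(0,A)$, and
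\begin{align}\label{deep}
M(x,1/A)\leq M(x,1)-\theta\log A\leq\log2-\theta\log A,\qquad x\in E.
\end{align}

Suppose that $E$ is not $\epsilon$-flat in $B(0,1)$. Then we can choose $x_0,\dots,x_N\in E$ one after another, each at distance more than $\epsilon$ from the affine span of the previous ones. The vectors $x_j-x_0$ have length at most $2$, and their determinant has modulus at least $\epsilon^N$. Let $\lambda_0,\dots,\lambda_N$ be the affine functions with $\sum\lambda_j=1$ and $\sum\lambda_j(z)x_j=z$. By Cramer's rule $|\nabla\lambda_j|\leq C\epsilon^{-N}$. Hence
\begin{align}\label{bary}
\Big|\lambda_j(z)-\frac1{N+1}\Big|\leq\frac1{2(N+1)},\qquad 0\leq j\leq N,
\end{align}
on a ball of radius $c\epsilon^N$ about the barycenter of the points $x_j$. By Lemma \ref{move} (i) this ball contains a point $z$ with
\begin{align}\label{lower}
u(z)\geq-C\log(1/\epsilon).
\end{align}

We pass a rational curve of degree $N$ through $z,x_0,\dots,x_N$. Let $\zeta_0,\dots,\zeta_N$ be the roots of $t^{N+1}=1$ and put
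\[
p_j(t)=\lambda_j(z)\prod_{i\neq j}\Big(1-\frac t{\zeta_i}\Big),\qquad q=\sum_{j=0}^Np_j,\qquad \gamma=\frac1q\sum_{j=0}^Np_jx_j .
\]
Then $q(0)=1$, $\gamma(0)=z$ and $\gamma(\zeta_j)=x_j$. By (\ref{bary}) we have $|p_j(t)|\leq(1+|t|)^N$ and $|q(\zeta_j)|=(N+1)|\lambda_j(z)|\geq1/2$. So there is $c_0<1$ such that the discs $\Delta_j=\{|t-\zeta_j|\leq c_0\}$ are disjoint and
\begin{align}\label{disc}
\tfrac14\leq|q(t)|\leq C,\qquad|\gamma(t)-x_j|\leq|t-\zeta_j|/c_0,\qquad t\in\Delta_j .
\end{align}
In particular $|\gamma|\leq2$ on these discs.

Write $\kappa=N/(N+1)$ and
\[
h(t)=\kappa\log|1-t^{N+1}|-\log|q(t)| .
\]
Since $\kappa(N+1)=N\geq\deg q$, the function $h$ is superharmonic on $\PP^1\setminus\{\zeta_0,\dots,\zeta_N\}$, including at $\infty$. Also $h(0)=0$. Outside the discs $\Delta_j$ we have $|1-t^{N+1}|\geq c(1+|t|)^{N+1}$, while $|q\gamma|\leq(N+1)(1+|t|)^N$ everywhere. Therefore
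\begin{align}\label{outer}
h\geq\log|\gamma|-C\qquad\text{on }\ \PP^1\setminus\textstyle\bigcup_j\Delta_j .
\end{align}
Let $\eta=(\theta-\kappa)/(1+\kappa)\in\,]0,1[$, so that $\theta-(1+\eta)\kappa=\eta$. The function $w=u\circ\gamma-(1+\eta)h$ is subharmonic in a neighborhood of the closure of
\[
D=\{t\in\PP^1;\ |\gamma(t)|<A,\ \ |t-\zeta_j|>c_0/A\ \text{ for all }j\},
\]
and $0\in D$. At a boundary point with $|\gamma(t)|=A$, inequality (\ref{outer}) gives
\[
w(t)\leq\log A-(1+\eta)\log A+C=C-\eta\log A.
\]
At a boundary point with $|t-\zeta_j|=c_0/A$, inequalities (\ref{disc}) give $\gamma(t)\in B(x_j,1/A)$ and $h(t)\geq-\kappa\log A-C$. By (\ref{deep}),
\[
w(t)\leq C-\theta\log A+(1+\eta)\kappa\log A=C-\eta\log A .
\]
The maximum principle yields $u(z)=w(0)\leq C-\eta k\log(1/\epsilon)$. As $\epsilon\leq1/2$, this contradicts (\ref{lower}) when $k$ is large enough in terms of $N$ and $\theta$.
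\end{proof}

From now on we fix $\theta=(2N+1)/(2N+2)$, so that $k$ depends only on $N$, and we write $A=\epsilon^{-k}$.

\begin{proof}[Proof of Theorem \ref{main}]
Let $K$ be $\epsilon$-non-flat and put $\Gamma=4\log A/(1-\theta)$. We claim that if $a\in K$, $R\leq1$ and $u$ is psh near $B(a,R)$, then
\begin{align}\label{star}
\sup_{K\cap B(a,R)}u\geq M(a,R)-\Gamma\nu(a,R).
\end{align}
Let $a_0=a$ and $R_j=RA^{-2j}$. Given $a_j\in K$, write $\nu_j=\nu(a_j,R_j)$. The set $K$ is not $\epsilon$-flat in $B(a_j,R_j/A)$. So Theorem \ref{key} gives a point $a_{j+1}\in K\cap B(a_j,R_j/A)$ with $\nu_{j+1}\leq\theta\nu_j$. By Lemma \ref{move} (i) and (\ref{convex}),
\[
M(a_{j+1},R_{j+1})\geq M(a_j,R_j/A)-2\nu_j\log(2A)\geq M(a_j,R_j)-4\nu_j\log A .
\]
Summing, we get $M(a_j,R_j)\geq M(a,R)-\Gamma\nu_0$ for all $j$. The balls $B(a_j,R_j)$ are nested and shrink to a point $x\in K\cap B(a,R)$. By upper semicontinuity $u(x)\geq M(a,R)-\Gamma\nu_0$, which proves (\ref{star}).

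Now let $u\in\LL$ satisfy $u\leq0$ on $K\cap B(a,r)$, and put $g(t)=M(a,e^t)$. By (\ref{star}) we have $g\leq\Gamma g'$ for $t\leq\log r$, where $g'$ is the right derivative. So $e^{-t/\Gamma}g(t)$ is non-decreasing there, and $g(\log r)\leq\Gamma$. Thus $M(a,\delta)\leq\Gamma(\delta/r)^{1/\Gamma}$ for $\delta\leq r$. For $\delta>r$ we have $M(a,\delta)\leq\Gamma+\log(\delta/r)\leq\Gamma(\delta/r)^{1/\Gamma}$. This proves (iii).

Clearly (iii) implies (ii). It also shows that $|p|\leq e^\Gamma\|p\|_{K\cap B(a,r)}$ on $B(a,rn^{-\Gamma})$ for $p\in\mathcal P_n$, and Cauchy's inequality gives (iv). Finally, apply (ii) or (iv) to an affine function $l$ with $|\nabla l|=1$. Since $\|l\|_{B(a,r)}\geq r$, either one yields $\|l\|_{K\cap B(a,r)}\geq e^{-\Gamma}r$. As $|l|$ is the distance to the hyperplane $\{l=0\}$, we obtain (i).
\end{proof}

\begin{proof}[Proof of Corollary \ref{structure}]
There is $u\in\LL$ with $u=-\infty$ on $P$ \cite[Chapter 5]{Kli}. Fix $T>1$, depending only on $N$, with $\theta_1=\theta(1+\log4/\log T)<1$. Put $\rho=1/(2TA)$ and
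\[
E_j=\{x;\ \nu(x,\rho^{j+1})>\theta_1\nu(x,\rho^{j-1})\}.
\]
If $x\in E_j\cap B(a,\rho^j)$, then Lemma \ref{move} (ii) gives $\nu(x,\rho^j/A)>\theta\nu(a,A\rho^j)$. By Theorem \ref{key}, $E_j$ is $\epsilon$-flat in $B(a,\rho^j)$.

Let $x\in P$, and let $b_n$ be the number of $j\in\{1,\dots,n\}$ with $x\notin E_j$. At least half of these $j$ have the same parity, so $\nu(x,\rho^{n+1})\leq\theta_1^{b_n/2}$. Since $u(x)=-\infty$, the series $\sum_n\nu(x,\rho^n)$ diverges by (\ref{convex}). Hence $\liminf b_n/\log n\leq2/\log(1/\theta_1)$.
\end{proof}

For Theorem \ref{lmi} we need to pass from polynomials of fixed degree to psh functions.

\begin{lemma}\label{transfer}
Let $K$ satisfy $\mathrm{LMI}(s)$, and let $L\geq2$ and $T,\eta>0$. There is $R_0\in\,]0,1/4]$ such that if $a\in K$, $R\leq R_0$, $\Lambda=\log(1/R)$, and $u$ is psh near $B(a,R)$ with $M(a,R)\leq0$, then
\[
M(a,R^{2s})\leq\eta\Lambda+\max\Big\{-T\Lambda,\ \sup_{x\in K\cap B(a,R^2)}M(x,R^L)\Big\}.
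\]
\end{lemma}
\begin{proof}
Put $d=2NL/\eta$ and fix an integer $n\geq Td$. The constants below do not depend on $u$, $a$ or $R$. Choose $z\in B(a,R^{2s})$ with $u(z)=M(a,R^{2s})$, and let $f$ be given by Proposition \ref{known} (i) for the function $d\cdot u$. By the sub-mean value inequality,
\[
|f(x)|\leq C(R/\rho)^Ne^{dM(x,\rho)}\qquad\text{whenever }B(x,\rho)\subset B(a,R).
\]
In particular $|f|\leq C$ on $B(a,R/2)$. So the Taylor polynomial $p$ of $f$ of degree $n$ at $a$ satisfies $|f-p|\leq CR^n$ on $B(a,R^2)$. By $\mathrm{LMI}(s)$ with $r=R^2$ and Taylor's formula, $|p(z)|\leq C\|p\|_{K\cap B(a,R^2)}$. Therefore
\[
e^{d\cdot u(z)}=|f(z)|\leq CR^{Td}+CR^{-NL}\sup_{x\in K\cap B(a,R^2)}e^{dM(x,R^L)}.
\]
Take logarithms and divide by $d$. Since $NL/d=\eta/2$, the lemma follows for small $R$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lmi}]
Assume first that $K$ satisfies $\mathrm{LMI}(s)$. Fix an integer $J\geq12s$, and take $R_0$ from Lemma \ref{transfer} with $L=2^{J+1}$, $T=3s$ and $\eta=1$. Let $a\in K$, $R\leq R_0$, and let $u$ be psh near $B(a,R)$. Write $Q(a,R)=\nu(a,R)\log(1/R)$. We claim that there are $x\in K\cap B(a,R^2)$ and $R'\leq R^4$ with
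\begin{align}\label{step}
Q(x,R')\leq\tfrac12Q(a,R),\qquad M(x,R')\geq M(a,R)-3sQ(a,R).
\end{align}
This is trivial if $\nu(a,R)=0$. Otherwise apply the lemma to $v=(u-M(a,R))/\nu(a,R)$. By (\ref{convex}) we have $M_v(a,R^{2s})\geq-(2s-1)\Lambda$, so the supremum in the lemma is at least $-2s\Lambda$. Thus some $x\in K\cap B(a,R^2)$ satisfies $M(x,R^L)\geq M(a,R)-3sQ(a,R)$. Since $M(x,R^2)\leq M(a,R)$, inequality (\ref{convex}) gives
\[
\sum_{j=1}^J\tfrac12Q(x,R^{2^{j+1}})\leq\sum_{j=1}^J\Big(M(x,R^{2^j})-M(x,R^{2^{j+1}})\Big)\leq3sQ(a,R).
\]
So one of the radii $R'=R^{2^{j+1}}$ satisfies (\ref{step}).

Iterating (\ref{step}) we get nested balls shrinking to a point of $K$. As in the proof of (\ref{star}) it follows that
\[
\sup_{K\cap B(a,R)}u\geq M(a,R)-6s\,\nu(a,R)\log(1/R),\qquad a\in K,\ R\leq R_0 .
\]
If $u\in\LL$ and $u\leq0$ on $K\cap B(a,r)$, with $r\leq R_0$, then $g(t)=M(a,e^t)$ satisfies $g\leq6s|t|g'$ for $t\leq\log r$. Hence $|t|^{1/(6s)}g(t)$ is non-decreasing there, and $g(\log r)\leq6s\log(1/r)$. We conclude that
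\begin{align}\label{logholder}
V_{K\cap B(a,r)}\leq6s\,b^{-1/(6s)}\log(1/r)\qquad\text{on }B(a,r^b),\quad b\geq1.
\end{align}
Letting $b\to\infty$ shows that $K$ is locally regular.

Next let $\eta>0$ and choose $L\geq2$ with $12s(L/2)^{-1/(6s)}\leq\eta$. Let $R$ be small, $r=R^2$, $\Lambda=\log(1/R)$, and let $u\in\LL$ satisfy $u\leq0$ on $K\cap B(a,2r)$. By (\ref{logholder}) we have $M(x,R^L)\leq\eta\Lambda$ for all $x\in K\cap B(a,r)$, and $M(a,R)\leq M(a,r)+\Lambda\leq13s\Lambda$. Lemma \ref{transfer} with $T=13s$, applied to $u-T\Lambda$, gives $M(a,r^s)\leq2\eta\Lambda=\eta\log(1/r)$. Thus $\mathrm{LMI}(s)$ implies
\[
\sup_{a\in K}\ \sup_{B(a,r^s)}V_{K\cap B(a,2r)}=o\big(\log(1/r)\big).
\]
If $K$ satisfies $\mathrm{LMI}(s')$ for all $s'>s$, we apply the above with $s'$ in place of $s$. For $u\in\LL$ we have
\[
M(a,(2r)^s)\leq M(a,r^{s'})+(s'-s)\log(1/r)+s\log2 ,
\]
and (\ref{littleo}) follows when $s'\to s$.

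Conversely, assume (\ref{littleo}) and fix $n$ and $\eta>0$. For $r$ at most some $r_1=r_1(n,\eta)$ we have $\|p\|_{B(a,r^s)}\leq r^{-\eta}\|p\|_{K\cap B(a,r)}$ for all $p\in\mathcal P_n$ and $a\in K$. Cauchy's inequalities then give $\mathrm{LMI}(s+\eta)$ for $|\alpha|\geq1$ and $r\leq r_1$. The case $\alpha=0$ is trivial, and larger $r$ are covered by increasing $c_n$.
\end{proof}

We turn to attractors. Fix a compact set $F\subset\Omega$ whose interior contains the closures of all the sets $f_i(\Omega)$. For a sequence $w=(i_1,i_2,\dots)$ in $\{1,\dots,m\}$ write $f_{w|n}=f_{i_1}\circ\dots\circ f_{i_n}$. By Montel's theorem and the maximum principle there is $\lambda<1$ such that $\diam g(F)\leq\lambda\diam g(\Omega)$ for every bounded holomorphic map $g:\Omega\to\C^N$. Hence
\begin{align}\label{small}
\diam f_{w|n}(\Omega)\leq\lambda^n\diam\Omega .
\end{align}
The sets $f_{w|n}(F)$ decrease to a point $\pi(w)$, and $K$ is the image of $\pi$. The invariant measure $\mu$ is the law of $\pi(w)$ when the letters of $w$ are independent with probabilities $p_i$, and its support is $K$. We write $\EE$ for the expectation over $w$.

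Since the Jacobians do not vanish, there is $c\in\,]0,1[$ such that $B(y,c)\subset F$ and $f_i(B(y,\rho))\supset B(f_i(y),c\rho)$ for all $y\in K$ and $\rho\leq c$. By induction,
\begin{align}\label{big}
f_{w|n}(F)\supset B(\pi(w),c^{n+1}).
\end{align}
If $u$ is psh and bounded above on $\Omega$, we define
\[
S_n=\sup_\Omega u\circ f_{w|n},\qquad \sigma_n=\max_Fu\circ f_{w|n},\qquad D_n=S_n-\sigma_n .
\]
Then $S_{n+1}\leq\sigma_n\leq S_n$, and $\sigma_n$ decreases to $u(\pi(w))$. Together with (\ref{big}) this gives
\begin{align}\label{telescope}
D_1+\dots+D_n\leq\sigma_0-\sigma_n,\qquad \sigma_n\geq M(\pi(w),c^{n+1}).
\end{align}

\begin{lemma}\label{contract}
Assume that $K$ lies in no proper analytic subset of $\Omega$. Then there is an integer $\ell$ such that every psh function $u$ which is bounded above on $\Omega$ satisfies
\[
\EE\big[\sigma_{j\ell}-u(\pi(w))\big]\leq\ell\,2^{-j}D_0,\qquad j\geq0 .
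\]
\end{lemma}
\begin{proof}
We first show that $\nu_u(x,0)=0$ for $\mu$-almost every $x$. Otherwise $Z=\{\nu_u(\cdot,0)\geq\eta\}$ has positive measure for some $\eta>0$. The conditional probability that $\pi(w)\in Z$, given the first $n$ letters, is $\mu(f_{w|n}^{-1}Z)$. By martingale convergence it tends to $1$ for some $w$, which we fix. By (\ref{telescope}) and (\ref{convex}) we have $D_1+\dots+D_n=O(n)$, so $D_n$ is bounded along a subsequence. Along a further subsequence $u\circ f_{w|n}-\sigma_n$ converges in $L^1_{\mathrm{loc}}(\Omega)$ to a psh function $v$.

Lelong numbers are invariant under local biholomorphisms and upper semicontinuous under $L^1_{\mathrm{loc}}$ convergence. So $\nu_v(x,0)\geq\eta$ at every point $x$ lying in $f_{w|n}^{-1}Z$ for infinitely many $n$ of the subsequence. These points have full $\mu$-measure. By Proposition \ref{known} (ii) the support $K$ of $\mu$ lies in a proper analytic subset of $\Omega$, a contradiction.

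Next consider the family $\mathcal F$ of psh functions on $\Omega$ with $u\leq1$ and $\max_Fu\geq0$. It is compact in $L^1_{\mathrm{loc}}(\Omega)$. For $\rho\leq c$ let $J_u(\rho)$ be the integral with respect to $d\mu(x)$ of the mean value of $u$ over $B(x,\rho)$. It is continuous in $u$, and non-decreasing and convex in $\log\rho$. As $\rho\to0$, the difference $J_u(\rho)-J_u(\rho/e)$ decreases to $\int\nu_u(x,0)\,d\mu(x)=0$. By Dini's theorem the convergence is uniform on $\mathcal F$, so $J_u(\rho)=o(\log(1/\rho))$ uniformly on $\mathcal F$.

By (\ref{telescope}) we have $\EE\sigma_n\geq J_u(c^{n+1})$. So there is $\ell$ such that $\EE\sigma_\ell\geq-\ell/2$ for all $u\in\mathcal F$. For a general non-constant $u$ we apply this to $(u-\sigma_0)/D_0$ and get
\[
\EE[\sigma_0-\sigma_\ell]\leq\ell D_0/2 .
\]
This also holds when $u$ is constant. By (\ref{telescope}) there is an index $n=n(u)\in\{1,\dots,\ell\}$ with
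\begin{align}\label{half}
\EE D_n\leq D_0/2,\qquad\EE[\sigma_0-\sigma_n]\leq\ell D_0/2 .
\end{align}

Define stopping times by $n_0=0$ and $n_{j+1}=n_j+n(u\circ f_{w|n_j})$, so that $j\leq n_j\leq j\ell$. Condition on the first $n_j$ letters and apply (\ref{half}) to $u\circ f_{w|n_j}$. By induction,
\[
\EE D_{n_j}\leq2^{-j}D_0,\qquad\EE[\sigma_{n_j}-\sigma_{n_{j+1}}]\leq\ell\,2^{-j-1}D_0 .
\]
Summing the second inequality gives $\EE[\sigma_{n_j}-u(\pi(w))]\leq\ell\,2^{-j}D_0$. The lemma follows because $\sigma_{j\ell}\leq\sigma_{n_j}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ifs}]
A proper analytic set is pluripolar. So assume that $K$ lies in no such set, and fix any probabilities $p_i>0$. Lemma \ref{contract} with $j=0$ gives $\sup_Ku\geq\sigma_0-\ell(S_0-\sigma_0)$. With $\vartheta=\ell/(\ell+1)$ this means that
\begin{align}\label{twoconst}
\max_Fu\leq\vartheta\sup_\Omega u\qquad\text{whenever }u\leq0\text{ on }K.
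\end{align}

Let $a=\pi(w)$, $r\leq1$, and let $u\in\LL$ be non-negative and vanish on $K\cap B(a,r)$. Let $n_0\geq0$ be the least integer with $\lambda^{n_0}\diam\Omega\leq r$, so $n_0\leq C\log(2/r)$. For $n\geq n_0$ we have $f_{w|n}(\Omega)\subset B(a,r)$ by (\ref{small}), and $u\circ f_{w|n}$ vanishes on $K$. Then (\ref{twoconst}) gives $S_{n+1}\leq\sigma_n\leq\vartheta S_n$, and by (\ref{telescope})
\begin{align}\label{decay}
M(a,c^{n+1})\leq\vartheta^{\,n+1-n_0}M(a,r),\qquad n\geq n_0 .
\end{align}
Since $\nu\leq1$, the case $n=n_0$ yields $M(a,r)\leq\vartheta M(a,r)+(n_0+1)\log(1/c)$. Hence $M(a,r)\leq C\log(2/r)$.

Given $0<\delta\leq r$, choose $n\geq-1$ with $c^{n+2}<\delta\leq c^{n+1}$. Then $M(a,\delta)\leq\vartheta^{\,n+1-n_0}M(a,r)$, by (\ref{decay}) if $n\geq n_0$ and trivially otherwise. Here $\vartheta^{\,n+1}\leq C\delta^\alpha$ with $\alpha=\log\vartheta/\log c$, and $\vartheta^{-n_0}M(a,r)\leq Cr^{-\beta}$ for some $\beta$. This proves (\ref{lochcp}), which also shows that $K$ is not pluripolar.
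\end{proof}

\begin{proof}[Proof of Theorem \ref{measures}]
Let $u\in\LL$. In the case of an attractor, $D_0$ is bounded independently of $u$, because $F$ contains a ball, $\Omega$ is bounded and $\nu\leq1$. By Lemma \ref{contract} and (\ref{telescope}), the left hand side of (\ref{meas}) is at most $C2^{-j}$ when $\delta\leq c^{j\ell+1}$. This gives (\ref{meas}) for $\delta\leq c$, and the remaining range follows from $\nu\leq1$.

Now let $\mu$ satisfy (\ref{nfm}), and put $I(r)=\int\nu(x,r)\,d\mu(x)$. Fix $T$ so large that $\eta=\log4/\log T$ satisfies
\[
\theta_2=(1+\eta)\big(1-\epsilon(1-\theta)\big)<1 .
\]
For $r\leq1$ take a maximal family of points $a_i\in K$ with mutual distances larger than $3r$. Partition $K$ into Borel sets $K_i$ with $K\cap B(a_i,r)\subset K_i\subset B(a_i,3r)$, and let $m_i=\inf_{y\in K_i}\nu(y,2TAr)$. Since $A\geq16$, Lemma \ref{move} (ii) gives
\[
\nu(x,r/A)\leq\nu(x,Ar)\leq(1+\eta)m_i,\qquad x\in K_i .
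\]
By Theorem \ref{key} and (\ref{nfm}), the better bound $\nu(x,r/A)\leq\theta\nu(a_i,Ar)\leq\theta(1+\eta)m_i$ holds on a subset of $K_i$ of measure at least $\epsilon\mu(K_i)$. Integrating and summing over $i$, we get $I(r/A)\leq\theta_2I(2TAr)$. As $I$ is non-decreasing and at most $1$, it follows that $I(r)\leq Cr^\alpha$ with $C,\alpha>0$ independent of $u$. The left hand side of (\ref{meas}) equals $\int_0^\delta I(r)\,dr/r$, so (\ref{meas}) holds.

In both cases, the mean value of $u$ over $B(x,\delta)$ lies between $u(x)$ and $M_u(x,\delta)$. Let $B$ be a ball containing all points within distance $1$ of $K$. For $u_1,u_2\in\LL$, inequality (\ref{meas}) gives
\[
\int|u_1-u_2|\,d\mu\leq C\delta^\alpha+C\delta^{-2N}\|u_1-u_2\|_{L^1(B)},\qquad0<\delta\leq1 .
\]
Optimizing in $\delta$ we obtain the H\"older continuity required in Proposition \ref{known} (iii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{bws}]
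By Theorems \ref{main}, \ref{lmi} and \ref{ifs}, each $a\in K$ lies in a compact set $K'\subset K$ which is locally regular in some chart. The rest of the argument is standard. Write $V=V_{K,\psi}$. The set $K$ is not pluripolar, so $V^*\in\LL_\psi$.

Take $r$ so small that $B(a,3r)$ lies in the chart, and let $C>0$ bound $V^*$ on this ball. Let $u\in\LL_\psi$ with $u|_K\leq0$. The function $\max\{C^{-1}u\log2,\ \log^+(|z-a|/r)\}$ equals its second entry for $2r\leq|z-a|\leq3r$. So it extends to a member of $\LL$ vanishing on $K'\cap B(a,r)$. Hence $V\leq(C/\log2)V_{K'\cap B(a,r)}$ near $a$, and $V^*(a)\leq0$. This holds for all $a\in K$, so $V=V^*$ is upper semicontinuous.

For lower semicontinuity put $\psi_0=(\psi-c)^+$, where $c>\max_{K\cup S}\psi$. This is a continuous exhaustion in $\LL_\psi$ vanishing on $K$. Let $u$ be as above, $z\in X$ and $0<\eta<1$. For large $R>\psi_0(z)$ we have $(1-\eta)u<\psi_0$ on $\{\psi_0=R\}$. Since $X$ is Stein, $(1-\eta)u$ is a decreasing limit of smooth psh functions $u_j$ \cite{FN}. For large $j$, compactness gives $u_j<\psi_0$ on $\{\psi_0=R\}$ and $u_j<\eta$ on $K$. The function equal to $\max\{u_j-\eta,\psi_0\}$ on $\{\psi_0\leq R\}$ and to $\psi_0$ elsewhere is then a continuous member of $\LL_\psi$. It vanishes on $K$, and its value at $z$ is at least $(1-\eta)u(z)-\eta$. So $V$ is a supremum of continuous functions.

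Thus $V$ is continuous, and Proposition \ref{source} completes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BV} L.~Bia\l as and A.~Volberg. Markov's property of the Cantor ternary set. {\em Studia Math.}, 104:259--268, 1993.

\bibitem{BE} L.~Bia\l as-Cie\.z and R.~Eggink. $L$-regularity of Markov sets and of $m$-perfect sets in the complex plane. {\em Constr. Approx.}, 27:237--252, 2008.

\bibitem{BP} L.~Bia\l as-Cie\.z and R.~Pierzcha\l a. H\"older continuity of Green functions for Markov sets. arXiv:2611.33131, 2026.

\bibitem{Bom} E.~Bombieri. Algebraic values of meromorphic maps. {\em Invent. Math.}, 10:267--287, 1970.

\bibitem{BM} L.~P. Bos and P.~D. Milman. Sobolev-Gagliardo-Nirenberg and Markov type inequalities on subanalytic domains. {\em Geom. Funct. Anal.}, 5:853--923, 1995.

\bibitem{BFKRW} R.~Broderick, L.~Fishman, D.~Kleinbock, A.~Reich, and B.~Weiss. The set of badly approximable vectors is strongly $C^1$ incompressible. {\em Math. Proc. Cambridge Philos. Soc.}, 153:319--339, 2012.

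\bibitem{CN} J.~Cheeger and A.~Naber. Lower bounds on Ricci curvature and quantitative behavior of singular sets. {\em Invent. Math.}, 191:321--339, 2013.

\bibitem{Dem} J.-P. Demailly. Regularization of closed positive currents and intersection theory. {\em J. Algebraic Geom.}, 1:361--409, 1992.

\bibitem{DN} T.-C. Dinh and V.-A. Nguy\^en. Characterization of Monge-Amp\`ere measures with H\"older continuous potentials. {\em J. Funct. Anal.}, 266:67--84, 2014.

\bibitem{FN} J.~E. Forn\ae ss and R.~Narasimhan. The Levi problem on complex spaces with singularities. {\em Math. Ann.}, 248:47--72, 1980.

\bibitem{FJW11} L.~Frerick, E.~Jord\'a, and J.~Wengenroth. Tame linear extension operators for smooth Whitney functions. {\em J. Funct. Anal.}, 261:591--603, 2011.

\bibitem{FJW16} L.~Frerick, E.~Jord\'a, and J.~Wengenroth. Whitney extension operators without loss of derivatives. {\em Rev. Mat. Iberoam.}, 32:377--390, 2016.

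\bibitem{JW} A.~Jonsson and H.~Wallin. {\em Function spaces on subsets of $\R^n$}. Math. Rep. 2, no.~1. Harwood, 1984.

\bibitem{KLW} D.~Kleinbock, E.~Lindenstrauss, and B.~Weiss. On fractal measures and Diophantine approximation. {\em Selecta Math. (N.S.)}, 10:479--523, 2004.

\bibitem{Kli} M.~Klimek. {\em Pluripotential theory}. Oxford University Press, 1991.

\bibitem{Lit} J.~Lithner. Comparing two versions of Markov's inequality on compact sets. {\em J. Approx. Theory}, 77:202--211, 1994.

\bibitem{Log} A.~Logunov. Nodal sets of Laplace eigenfunctions: polynomial upper estimates of the Hausdorff measure. {\em Ann. of Math. (2)}, 187:221--239, 2018.

\bibitem{Ng} N.~C. Nguyen. Regularity of the Siciak-Zaharjuta extremal function on compact K\"ahler manifolds. arXiv:2305.04171, 2023.

\bibitem{OT} T.~Ohsawa and K.~Takegoshi. On the extension of $L^2$ holomorphic functions. {\em Math. Z.}, 195:197--204, 1987.

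\bibitem{PP} W.~Paw\l ucki and W.~Ple\'sniak. Markov's inequality and $C^\infty$ functions on sets with polynomial cusps. {\em Math. Ann.}, 275:467--480, 1986.

\bibitem{Pom} Ch. Pommerenke. Uniformly perfect sets and the Poincar\'e metric. {\em Arch. Math. (Basel)}, 32:192--199, 1979.

\bibitem{SZ} A.~Sadullaev and A.~Zeriahi. H\"older regularity of generic manifolds. {\em Ann. Sc. Norm. Super. Pisa Cl. Sci. (5)}, 16:369--382, 2016.

\bibitem{Sic62} J.~Siciak. On some extremal functions and their applications in the theory of analytic functions of several complex variables. {\em Trans. Amer. Math. Soc.}, 105:322--357, 1962.

\bibitem{Sic97} J.~Siciak. Wiener's type sufficient conditions in $\C^N$. {\em Univ. Iagel. Acta Math.}, 35:47--74, 1997.

\bibitem{Siu} Y.-T. Siu. Analyticity of sets associated to Lelong numbers and the extension of closed positive currents. {\em Invent. Math.}, 27:53--156, 1974.

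\bibitem{Sn} A.~S. Sn\ae bjarnarson. Rapid polynomial approximation on Stein manifolds. arXiv preprint, December 2016.

\bibitem{Sta} R.~Stankewitz. Uniformly perfect analytic and conformal attractor sets. {\em Bull. London Math. Soc.}, 33:320--330, 2001.

\bibitem{Vu} D.-V. Vu. Complex Monge-Amp\`ere equation for measures supported on real submanifolds. {\em Math. Ann.}, 372:321--367, 2018.

\bibitem{Wal} M.~Waldschmidt. {\em Nombres transcendants et groupes alg\'ebriques}. Ast\'erisque 69--70, 1979.

\bibitem{Zer91} A.~Zeriahi. Fonction de Green pluricomplexe \`a p\^ole \`a l'infini sur un espace de Stein parabolique et applications. {\em Math. Scand.}, 69:89--126, 1991.

\bibitem{Zer96} A.~Zeriahi. Approximation polynomiale et extension holomorphe avec croissance sur une vari\'et\'e alg\'ebrique. {\em Ann. Polon. Math.}, 63:35--50, 1996.

\end{thebibliography}
\end{document}
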